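# Mass generation for the two dimensional O(N) Linear Sigma Model for every N ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-point function of the continuum $O(N)$ Linear Sigma Model on $\mathbb R^2$ decays exponentially for every $N\ge3$, at every coupling and temperature. The same holds for all observables with zero $O(N)$ average, for all functions of one component when $N=3,4$, and for all observables when $N$ is large. As $N\to\infty$, the mass converges to the solution of the gap equation, and the finite dimensional marginals converge to those of a massive Gaussian Free Field (GFF) in total variation at the optimal rate $1/N$. This strengthens a theorem of Delgadino and Smith, which gives the rate $N^{-1/2}$ and a mass only in the limit.

## 1. Introduction

Fix $\lambda>0$ and $\beta\ge0$. On the torus $\Lambda_L$ of side $L$, the $O(N)$ Linear Sigma Model is the probability measure $\nu^N_L$ on $\mathcal D'(\Lambda_L)^N$ with formal density
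$$\exp\Big(-\int_{\Lambda_L}\frac12|\nabla\Phi|^2+\frac{\lambda}{4N}:\!\big(|\Phi|^2-N\beta\big)^2\!:\,dx\Big)\prod_x d\Phi(x),\tag{1.1}$$
where Wick ordering refers to the GFF of unit mass. We follow the conventions of Delgadino and Smith [DS], and call any subsequential limit $\nu^N$ as $L\to\infty$ a *periodic state*.

The quartic term is a soft form of the constraint in the Non-Linear Sigma Model. Polyakov [Po] predicted that for $N\ge3$ it generates a mass, however large $\beta$ is. Call $F$ *cylindrical* if $F(\Phi)=\psi(\Phi.f_1,\dots,\Phi.f_k)$ with $f_a\in C_c^\infty(\mathbb R^2)$, and *Lipschitz* if $\psi$ is. Write $F_z$ for the translate of $F$ and $\bar F$ for its average over $O(N)$. The prediction is that for some $\kappa>0$
$$\big|\operatorname{Cov}^{\nu^N}(F,H_z)\big|\le Ce^{-\kappa|z|},\qquad z\in\mathbb R^2.\tag{1.2}$$
The *mass* $M(\nu^N)$ is the supremum of those $\kappa$ for which (1.2) holds for all linear $F$ and $H$.

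With an ultraviolet cutoff, mass generation at large $N$ is due to Kupiainen [Ku1], see also Kopper [Ko]. Exponential decay of the two-point function of the lattice spin model for every $N\ge3$ was proved recently by OpenAI [O1] and, by a different method, by Ding, Huang and Yang [DHY]. A gap including invariant observables is proved for $N=4$ in [O2]. See [Pe] for anisotropy and general boundary conditions, and [Os] for the $\mathbb{RP}^2$ model. These theorems do not apply to (1.1). At lattice spacing $\epsilon$ the spins are unbounded, their typical squared length diverges like $\ln\epsilon^{-1}$, and one needs a mass of order $\epsilon$ in lattice units.

In the continuum, Kupiainen [Ku2] established the $1/N$ expansion of the pressure, and [SSZZ] treated the large $N$ limit on a torus at large mass. The closest result is [DS, Theorem 1.1]. Let $m_*\in(0,1)$ solve the gap equation
$$\frac{m_*^2}{\lambda}+\frac1{2\pi}\ln m_*=-\beta.\tag{1.3}$$
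That theorem compares the law $P_i\nu^N$ of one component with the GFF $\mu_{m_*}$ on smooth observables, with error $O(N^{-1/2})$. It therefore yields (1.2) up to an additive error $O(N^{-1/2})$. The authors leave the mass gap at finite $N$ open, and expect the correct rate to be $N^{-1}$.

**Theorem 1.1.** *For all $\lambda>0$ and $\beta\ge0$ there exist $\kappa>0$ and $N_0$ with the following property. Let $N\ge3$, let $\nu^N$ be a periodic state, and let $F,H$ be Lipschitz cylindrical functionals. Then (1.2) holds, with $C$ independent of $z$, in each of these cases:*

1. *$\bar F=0$. In particular, $M(\nu^N)\ge\kappa$ for every $N\ge3$.*
2. *$N\in\{3,4\}$ and $F$ depends on a single component.*
3. *$N\ge N_0$.*

**Theorem 1.2.** *Let $\lambda>0$, $\beta\ge0$, and let $\nu^N$ be any periodic states.*

1. *Given $f_1,\dots,f_k\in C_c^\infty(\mathbb R^2)$ and $q\ge0$, there is $C$ independent of $N$ such that*
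$$\Big|\int\psi(\Psi.f_1,\dots,\Psi.f_k)\,d(P_i\nu^N-\mu_{m_*})(\Psi)\Big|\le\frac CN\tag{1.4}$$
*for every measurable $\psi$ with $|\psi(x)|\le(1+|x|)^q$.*
2. *The rate is optimal: for $f\ne0$ there is $c>0$ such that the fourth cumulant of $\Phi_i.f$ is at most $-c/N$ for large $N$.*
3. *$M(\nu^N)\to m_*$ as $N\to\infty$.*

Since $\ln m_*=-2\pi\beta+O(\lambda^{-1})$, the last statement gives Polyakov's scaling for the true mass at large finite $N$. We do not prove (1.2) for invariant observables when $5\le N<N_0$, nor for those not covered by case 2 when $N=3,4$. We also do not address uniqueness of the periodic state.

The proof of case 1 has three parts.

- In Section 2 we prove a finite size criterion that is uniform in the ultraviolet cutoff. It is in the spirit of [Si, AS], but uses only the positivity of the random walk representation, and so applies to every $N$.
- In Section 3 we write $\Phi$ as a compactly supported kernel applied to a perturbed white noise, and rotate that noise independently in each unit cell. This exhibits the continuum measure as a mixture of finite range $SO(3)$ spin systems, with no divergence left.
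- We then verify the criterion using the fourth order rotation inequality of [O1]. Appendix A extends that inequality to many-body interactions with unbounded coefficients.

Section 4 contains the large $N$ estimates, and Section 5 passes to the plane. Case 3 uses the box doubling argument of [O2].

### 1.1 Notation

Constants $c,C$ may depend on $\lambda$ and $\beta$ but never on $L$. They are independent of $N$, except in Section 3 and in (1.2).

For $L\ge10$ we tile $\Lambda_L$ by closed square *cells* $\square_x$ of side $\ell=L/(10\lceil L/10\rceil)\in[\frac12,1]$, indexed by a discrete torus. The *ring* $A_x$ is the open concentric square of side $3\ell$ with $\square_x$ removed. The *block* of $x$ is the concentric square of side $5\ell$. We set
$$\Phi_i(\square_x)=\int_{\square_x}\Phi_i,\qquad Q_x=\int_{A_x}\Phi_1\Phi_2 .$$
Cells are *$R$-separated* if their centres are at mutual distance at least $R-2$. We fix a smooth partition of unity $\chi_x$, with $\chi_x$ supported in $\square_x\cup A_x$. A *polynomial of degree $d$* in a Gaussian field is an element of the sum of its Wiener chaoses of order at most $d$.

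## 2. The Linear Sigma Model on the Torus

### 2.1 The Gap Equation and Classical Estimates

Let $\mu$ be the law of $N$ independent GFFs on $\Lambda_L$ with covariance $G=(m^2-\Delta)^{-1}$. With Wick ordering relative to $\mu$, set
$$d\nu=Z^{-1}e^{-V}d\mu,\qquad V=\frac\lambda{4N}\int_{\Lambda_L}:\!|\Phi|^4\!:dx .$$
By [DS, Lemma 3.3], $\nu^N_L=\nu$ for a mass $m=m(N,L)$. As $L\to\infty$, this mass tends to the solution $\bar m_N$ of (1.3) with $\frac1{2\pi}$ replaced by $(1+\frac2N)\frac1{2\pi}$. Hence
$$m_*\le\bar m_N\le\min(1,\,m_*+C/N).\tag{2.1}$$
In Sections 2–4, $m\in[m_*/2,1]$ is arbitrary. We use four known facts.

**(F1) Stability** [DS, Lemma 3.13]. For $q>0$, $1\le\mathbb E^\mu e^{-qV}\le e^{C_qL^2}$, uniformly in $N$.

**(F2) Checkerboard estimate** ([GRS2, Theorem A.1], [DS, Lemma D.3]). There is $p_0$, independent of $N$ and $L$, with the following property. If $\Lambda_L$ is tiled by equal squares $B$ of side at least $1$, and $F_B$ depends on the field in $B$, then $\mathbb E^\mu\prod_B|F_B|\le\prod_B\|F_B\|_{L^{p_0}(\mu)}$.

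**(F3) Chessboard estimate** [FS, FILS]. Suppose the tiling has an even number of squares per side and $n_B$ squares in all. Let $\theta_{B'}F_B$ be the image of $F_B$ in $B'$ under successive reflections. Then, for any set $S$ of squares,
$$\Big|\mathbb E^\nu\prod_{B\in S}F_B\Big|\le\prod_{B\in S}\Big(\mathbb E^\nu\prod_{B'}\theta_{B'}F_B\Big)^{1/n_B}.$$
This also holds for the nearest neighbour lattice approximation, if the sides of the squares lie on lattice lines.

**(F4) Lattice approximation** ([GRS1, GRS2], [DS, Section 3]). Fix $N$ and $L$. Let $F$ be a bounded continuous cylindrical functional, or a product of smeared Wick monomials. Then the lattice version of $\mathbb E^\mu[Fe^{-qV}]$ converges as $\epsilon\to0$. The same holds with a small quadratic term added to $V$.

### 2.2 Uniform in N Local Estimates

**Lemma 2.1.** *Let $\rho\ge1$.*

(a) *There are $C_\rho$ and $p_\rho$ such that, if $F_x\ge0$ depends on the field within distance $\rho$ of $\square_x$, then for every set $S$ of cells*
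$$\mathbb E^\nu\prod_{x\in S}F_x\le\prod_{x\in S}C_\rho\|F_x\|_{L^{p_\rho}(\mu)}.$$

(b) *If $X$ is a polynomial of degree $d$ in the field in a square of side $\rho$, then $\|X\|_{L^q(\nu)}\le C_{d,q}\,\rho^d\|X\|_{L^2(\mu)}$.*

*Proof.* Take a tiling as in (F3) with squares of side $s\ge1$. Apply (F3), then Cauchy–Schwarz to remove $e^{-V}$, then (F1) and (F2). For $F_B\ge0$ this gives
$$\mathbb E^\nu\prod_{B\in S}F_B\le\prod_{B\in S}e^{Cs^2}\|F_B\|_{L^{2p_0}(\mu)}.\tag{2.2}$$
Choose $s$ comparable to $20\rho$, and use the four tilings shifted by $0$ or $s/2$ in each direction. The set $S$ in (a) splits into boundedly many classes, in each of which the $F_x$ live in distinct squares of one tiling. Hölder's inequality and (2.2) prove (a).

For (b), apply (2.2) to $|X|^{q\rho^2}$ and use hypercontractivity:
$$\|X\|_{L^q(\nu)}\le\|X\|_{L^{q\rho^2}(\nu)}\le C\|X\|_{L^{2p_0q\rho^2}(\mu)}\le C\rho^d\|X\|_{L^2(\mu)}.$$
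If $L$ is too small for such a tiling, Hölder's inequality and (F1) give both claims directly. ∎

### 2.3 A Finite Size Criterion

**Proposition 2.2.** *Let $N\ge2$, $R\ge50$ and $s\in(0,1)$. Suppose that for all $n$ and all $R$-separated $a,b,x_1,\dots,x_n$,*
$$\Big|\mathbb E^\nu\Big[\Phi_1(\square_a)\Phi_1(\square_b)\prod_{i=1}^nQ_{x_i}\Big]\Big|\le C_0\eta^n.\tag{2.3}$$
*Let $a,b$ be cells whose centres are at distance $d\ge2(R+1)$, and let $n$ be the largest even integer with $(n+2)(R+1)\le d$. Then*
$$0\le\mathbb E^\nu[\Phi_1(\square_a)\Phi_1(\square_b)]\le C_sC_0^{1-s}\big(C_sR\,\eta^{1-s}\big)^n,$$
*where $C_s$ does not depend on $N$ or $R$.*

*Proof.* We work on a lattice whose spacing $\epsilon$ divides $\ell$, and let $\epsilon\to0$ at fixed $L$. Regard $V$ as a function of $|\Phi|^2$. It is a sum of single site terms and is bounded below.

Let $P_{y,y'}$ be the measure on paths from $y$ to $y'$ of the walk with generator $\Delta_\epsilon$. Its duration $T$ is weighted by $e^{-m^2T}dT$, and its total mass is $G_\epsilon(y,y')$. Let $\mathsf l_\omega$ be the occupation density of a path $\omega$. The random walk representation [BFS] states that
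$$\mathbb E^\mu\Big[F(|\Phi|^2)\prod_{j=1}^{2k}\Phi_{i_j}(y_j)\Big]=\sum_\pi\int\mathbb E^\mu F\Big(|\Phi|^2+2\sum_\omega\mathsf l_\omega\Big)\prod_{\{j,j'\}\in\pi}P_{y_j,y_{j'}}(d\omega),\tag{2.4}$$
where $\pi$ runs over pairings of indices of equal colour $i_j=i_{j'}$. For $F\ge0$ every term is nonnegative. In particular, the two-point function to be bounded is the total mass of the positive measure
$$\mathbf P(d\omega)=Z^{-1}\,\mathbb E^\mu\big[e^{-V(|\Phi|^2+2\mathsf l_\omega)}\big]\int_{\square_a}\int_{\square_b}P_{y,y'}(d\omega)\,dy\,dy'.$$

**Step 1: time spent in rings.** For $n$ even and $R$-separated cells,
$$\int\prod_{i=1}^n\Big(\int_{A_{x_i}}\mathsf l_\omega\Big)d\mathbf P\le\mathbb E^\nu\Big[\Phi_1(\square_a)\Phi_1(\square_b)\prod_{i=1}^nQ_{x_i}\Big].\tag{2.5}$$
Indeed, the left side integrates over paths with one marked time in each ring. Cut the path at the marks and colour the pieces $1,2,1,\dots$. Each order of the marks gives a different term in the expansion (2.4) of the right side.

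**Step 2: crossings.** A *crossing* of $A_x$ is a piece of path that jumps into $A_x$ from a site $u\in\square_x$, stays in $A_x$ for a time $T$, and jumps to a site $u'$ on the outer boundary. Let $\mathbf e_x$ be the sum, over entrance and exit bonds, of the restriction of $P$ to paths inside $A_x$ joining those bonds. By the Markov property, $P_{y,y'}$ with one marked crossing is $\int\mathbf e_x(d\gamma)\,P_{y,u}\otimes P_{u',y'}$. We claim that for small $\epsilon$
$$\int T^{-q}\,d\mathbf e_x\le C_q,\qquad q\ge0.\tag{2.6}$$

Stop the crossing when it first leaves the concentric square of side $2\ell$. The mass of these initial pieces is at most the effective conductance between $\square_x$ and the exterior of that square. This is bounded, by the Dirichlet principle.

The walk must then travel a further distance $1/5$, which takes a time $\tau$. For $t\ge\epsilon^2$, the exponential martingale gives $\mathbb P(\tau\le t)\le Ce^{-c/\sqrt t}$. For $t\le\epsilon^2$, at least $k=\lceil1/(5\epsilon)\rceil$ jumps are needed, so $\mathbb P(\tau\le t)\le(4t/\epsilon^2)^k/k!\le C_qt^{q+1}$. This proves (2.6).

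**Step 3: a disseminated estimate.** Define the local observable
$$O_x=\int\mathbf e_x(d\gamma)\,T^{-q}\big(\Phi_1(u)\Phi_2(u')+\Phi_2(u)\Phi_1(u')\big)\,e^{V(|\Phi|^2)-V(|\Phi|^2+2\mathsf l_\gamma)}.$$
It is invariant under the symmetries of its block. Let $x$ run over the centres of a tiling by $n_B$ blocks. We claim that
$$\limsup_{\epsilon\to0}\mathbb E^\nu\prod_xO_x\le C_q^{n_B}.\tag{2.7}$$

By (2.4), $Z\,\mathbb E^\nu\prod_xO_x=\int e^{-V}\prod_xT_x^{-q}\,d\mathbf M$. Here $\mathbf M$ is a positive measure, independent of $V$, on the following data: one coloured crossing per block, paths pairing their ends, and a field $\Phi\sim\mu$. The function $V$ is evaluated at $|\Phi|^2$ plus twice the total occupation density. By Cauchy–Schwarz and $Z\ge1$,
$$\Big(\mathbb E^\nu\prod_xO_x\Big)^2\le\int\prod_xT_x^{-2q-1}d\mathbf M\cdot\int e^{-2V}\prod_xT_x\,d\mathbf M.\tag{2.8}$$

The first factor is a Gaussian expectation. Since $\Phi_1$ and $\Phi_2$ are independent, every propagator in it joins two different blocks, whose rings are at distance at least $1$. Let $\bar G(x,x')$ be the maximum of $G_\epsilon$ between the closures of two such rings. Then $\sum_{x'\ne x}\bar G(x,x')\le C$, so the sum over the matchings of each colour is at most $C^{n_B}$. By (2.6), the first factor is at most $C_q^{n_B}$.

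The second factor is at most $\mathbb E^\mu[e^{-2V}\prod_xQ_x]$. To see this, expand the latter by (2.4). Two paths, of colours $1$ and $2$, leave a point $y_x\in A_x$, and each ends in another ring. Cut both at their first exit from $A_x$. Keep only the configurations in which, for every $x$, one exits inwards and the other outwards. The two initial pieces then form a crossing with a marked time, whose measure is $T\,\mathbf e_x$, and the remaining pieces are unconstrained. These configurations give exactly the second factor.

Finally, by (F4), Cauchy–Schwarz, (F1) and (F2), the limit of $\mathbb E^\mu[e^{-2V}\prod_xQ_x]$ is at most $C^{n_B}$. This proves (2.7).

**Step 4: fast crossings.** Let $a,b,x_1,\dots,x_n$ be $R$-separated, and let $\mathcal V$ be the event that $\omega$ visits every $\square_{x_i}$. On $\mathcal V$ the path crosses each $A_{x_i}$. Let $T_i$ be the duration of the first such crossing. Then
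$$\limsup_{\epsilon\to0}\int_{\mathcal V}\prod_iT_i^{-q}\,d\mathbf P\le C_q^{n+1}.\tag{2.9}$$

By Hölder's inequality, at the cost of replacing $q$ by $25q$, we may assume that all $x_i$ are congruent modulo $5$. Their blocks then belong to one tiling. Cutting and colouring as in Step 1 bounds the integral by $\mathbb E^\nu[\Phi_1(\square_a)\Phi_j(\square_b)\prod_iO_{x_i}]$, where $j\in\{1,2\}$ is fixed by the parity of $n$. Now apply (F3). The factors $O_{x_i}$ are controlled by (2.7), and the two linear factors by (F4) and Lemma 2.1(a).

**Step 5: conclusion.** Given $\omega$, let $y_0$ be its starting point. Let $y_{i+1}$ be the site to which $\omega$ jumps when it leaves the disc of radius $R$ about $y_i$ for the last time. By the choice of $n$, the points $y_1,\dots,y_n$ exist, and cells containing them are $R$-separated from each other and from $a,b$. There are at most $(CR)^n$ possible sequences of cells. For each of them, Hölder's inequality gives
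$$\mathbf P(\mathcal V)\le\Big(\int_{\mathcal V}\prod_iT_i\,d\mathbf P\Big)^{1-s}\Big(\int_{\mathcal V}\prod_iT_i^{-(1-s)/s}\,d\mathbf P\Big)^s.$$
Use (2.5), (F4) and (2.3) for the first factor, and (2.9) for the second. ∎

## 3. Mass Generation at Finite N

In this section $N\ge3$ is fixed and constants may depend on it.

**Proposition 3.1.** *The bound (2.3) holds with $C_0$ and $\eta=\eta(R)$ independent of $L$, and $R^p\eta(R)\to0$ as $R\to\infty$ for every $p$.*

### 3.1 A Twist Estimate

Let $T_1,T_2,T_3$ be the standard basis of $\mathfrak{so}(3)$, so that $[T_1,T_2]=T_3$ and $T_3$ rotates the first two coordinates. On a discrete torus with the maximum distance, consider spins $g_x\in SO(3)$ with law proportional to $e^{-\sum_xH_x}\prod_xdg_x$. Write $\langle\cdot\rangle$ for the expectation. We assume:

- $H_x$ is a smooth function of $(g_y)_{|y-x|\le r}$, invariant under a common left multiplication.
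- $K_x\ge1$ bounds the derivatives of $H_x$ of order one to four, along the vector fields generated by left multiplication of single spins by $e^{tT_i}$.

A function $F$ has *charge* $q\in\mathbb Z$ if $F(e^{\theta T_3}g)=e^{iq\theta}F(g)$.

**Proposition 3.2.** *There are $R_0$ and $C$, depending only on $r$, with the following property. Let $R\ge R_0$, let the torus have side greater than $12R$, and set*
$$D=\{R<|x|\le4R\},\qquad Y=R^{-2}\sum_{x\in D}K_x^2 .$$
*Suppose $F$ has nonzero charge and depends on the spins in $\{|x|\le R\}$. Then $F'=\langle F\mid g_x,\,|x|>4R\rangle$ has the same charge, depends on the spins in $\{|x|\le5R\}$, and satisfies*
$$\|F'\|_\infty\le\frac{CY}{\ln R}\|F\|_\infty .$$

The proof is in Appendix A.

### 3.2 Cellwise Rotations

The kernel of $(m^2-\Delta)^{-1/2}$ on $\mathbb R^2$ is $k_0(x)=e^{-m|x|}/(2\pi|x|)$. Let $k$ be $k_0$ multiplied by a smooth radial cutoff at a large radius. Then $k_0-k$ is small in the Schwartz topology. Hence
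$$\hat S(p)=(m^2+|p|^2)\hat k(p)^2-1$$
is a Schwartz function, and we fix the radius so that $|\hat S|\le\frac12$. The kernel $S=(m^2-\Delta)(k*k)-\delta$ is smooth and compactly supported. We periodize these kernels and define $\xi$ by $\Phi=k*\xi$.

Under $\mu$, the field $\xi$ has covariance $(1+S)^{-1}$. Let $\mathbb W$ be the law of $N$-component white noise. Under $\nu$, the law of $\xi$ is then proportional to $e^{-\sum_xH_x}d\mathbb W$, where
$$H_x(\xi)=\frac12\langle1_{\square_x}\xi,S\xi\rangle+\frac\lambda{4N}\int_{\square_x}:\!|k*\xi|^4\!:dy .$$
The Wick constants of $\Phi$ under $\mu$ and of $k*\xi$ under $\mathbb W$ differ by a bounded amount, and $k*k$ has a logarithmic singularity. So $H_x$ is an $O(N)$-invariant polynomial of degree $4$ in the noise in the cells within a fixed distance $r$ of $x$, with bounded $L^2(\mathbb W)$ norm. The observables $\Phi_1(\square_x)$ and
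$$\mathcal Q_x=\int_{A_x}(\Phi_1+i\Phi_2)^2$$
are also such local polynomials, though not invariant. Note that $Q_x=\frac12\operatorname{Im}\mathcal Q_x$.

For $g=(g_x)$, let $g\xi$ be obtained by applying $g_x\in SO(3)$ to the first three components of $\xi$ on $\square_x$. This action preserves $\mathbb W$. Split the Wiener kernels of a local polynomial $X$ by cells and components. This gives
$$X(g\xi)=\sum_\alpha c_\alpha(g)X_\alpha(\xi),$$
where the number of terms is bounded, the $c_\alpha$ are monomials in the matrix entries, and the $X_\alpha$ are local polynomials with $\|X_\alpha\|_2\le C\|X\|_2$.

Thus, for almost every $\xi$, the functions $g\mapsto H_x(g\xi)$ define a spin system as in Section 3.1. Denote its expectation by $\langle\cdot\rangle_\xi$. Averaging over $g$ and using the invariance of $\mathbb W$ gives
$$\mathbb E^\nu F=\mathbb E^\nu\big\langle F(g\xi)\big\rangle_\xi .\tag{3.1}$$
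Let $K_x(\xi)$ be $1$ plus the sum of $|X_\alpha(\xi)|$ over the expansions of $H_x$, $\mathcal Q_x$ and $\Phi_1(\square_x)$, multiplied by a large constant. Then $K_x$ is admissible in Section 3.1, and it bounds $|\mathcal Q_x(g\xi)|$ and $|\Phi_1(\square_x)(g\xi)|$ for all $g$.

**Lemma 3.3.** *For every set $S$ of cells, $\mathbb E^\nu\prod_{x\in S}K_x^2\le C^{|S|}$.*

*Proof.* The field $\xi$ is not a local function of $\Phi$, so we write
$$\xi=\xi^0+h,\qquad\xi^0=(m^2-\Delta)k*\Phi,\qquad h=\varrho*\Phi .$$
Here $\hat\varrho=-\hat S(1+\hat S)^{-1}(m^2+|p|^2)\hat k$ is a Schwartz function, and $\xi^0$ is local in $\Phi$.

Under $\mu$, the field $\xi^0$ has covariance $1+S$. Its restriction to a bounded set $U$ therefore has a density with respect to white noise. The squared $L^2$ norm of this density is $\det(1-S_U^2)^{-N/2}\le C$, where $S_U=1_US1_U$.

Each $X_\alpha$ satisfies Taylor's formula $X_\alpha(\xi^0+h)=\sum_{j\le4}D^jX_\alpha(\xi^0)[h^{\otimes j}]/j!$. This is clear for polynomials in finitely many coordinates. It passes to the limit in probability, because the laws of $\xi$ and $\xi^0$ are absolutely continuous with respect to $\mathbb W$. Hence
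$$K_x\le\mathcal N_x\big(1+\|h\|_{L^2(U_x)}\big)^4,$$
where $U_x$ is a bounded neighbourhood of $\square_x$ and $\mathcal N_x=C(1+\sum_{\alpha,j}\|D^jX_\alpha(\xi^0)\|_{L^2})$. The variable $\mathcal N_x$ is local in $\Phi$ and has bounded moments under $\mu$. Lemma 2.1(a) gives $\mathbb E^\nu\prod_{x\in S}\mathcal N_x^4\le C^{|S|}$.

Next, $\|h\|_{L^2(U_x)}\le\sum_yw(x-y)M_y$, where $M_y=\|\chi_y\Phi\|_{H^{-1}}$ and $w\ge0$ satisfies $w_0:=\sum w\le C$. By Cauchy–Schwarz, it remains to bound
$$\Theta(c)=\ln\mathbb E^\nu\exp\sum_yc_yM_y\qquad\text{at}\qquad c_y=\sum_{x\in S}w(x-y)\le w_0 .$$
Fernique's theorem and Lemma 2.1(a) give $\Theta(w_01_{S'})\le C|S'|$ for every set $S'$. Since $c$ is the average over $t\in[0,w_0]$ of $w_01_{\{c>t\}}$, convexity gives $\Theta(c)\le Cw_0^{-1}\sum_yc_y=C|S|$. ∎

### 3.3 Proof of Proposition 3.1

Set $R_j=5^jR_0$, and for large $R$ let $J$ be maximal with $R_J\le R/10$. Let $Y_{ij}$ be the quantity $Y$ of Proposition 3.2 at radius $R_j$ about $x_i$. The function $g\mapsto\mathcal Q_{x_i}(g\xi)$ and its conjugate have charges $\pm2$.

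Apply Proposition 3.2 successively at the radii $R_0,\dots,R_{J-1}$. Given the spins outside the box of radius $4R_{J-1}$ about $x_i$, the conditional expectation of $Q_{x_i}$ is then at most
$$K_{x_i}\prod_{j<J}\frac{CY_{ij}}{j+1}$$
in absolute value. These boxes do not interact with each other, and they contain none of the spins on which $\Phi_1(\square_a)$ and $\Phi_1(\square_b)$ depend. By (3.1), the left side of (2.3) is at most
$$\Big(\frac{C^J}{J!}\Big)^n\,\mathbb E^\nu\Big[K_aK_b\prod_iK_{x_i}\prod_{i,j}Y_{ij}\Big].$$
Each $Y_{ij}$ is, up to a constant, an average of $K_x^2$ over an annulus, and the annuli are disjoint. Expanding the product and using Lemma 3.3 bounds the expectation by $C^{n(J+1)+2}$. Thus $\eta\le C^{J+1}/J!$, with $J\ge c\ln R$. ∎

## 4. Large N Limit on the Torus

Constants are again independent of $N$. Set
$$\mathsf J=\;:\!|\Phi|^2\Phi\!:,\qquad\sigma=N^{-1/2}:\!|\Phi|^2\!:,\qquad\Pi(x)=G(x)^2 .$$
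As an operator, $\Pi$ acts by convolution and is positive. Gaussian integration by parts gives, for a polynomial $X$,
$$\mathbb E^\nu[(\Phi_i.f)X]=\mathbb E^\nu\big\langle Gf,\;D_iX-\tfrac\lambda NX\mathsf J_i\big\rangle.\tag{4.1}$$
Versions with singular $f$ follow by mollification. We also use Wick's formula
$$\Phi(x)\cdot\mathsf J(y)=\;:\!\Phi(x)\cdot\mathsf J(y)\!:+(N+2)\,G(x-y):\!|\Phi(y)|^2\!:.\tag{4.2}$$

Error terms are estimated by the following *counting rule*. A smeared invariant Wick monomial of degree $2j$ has $L^2(\mu)$ norm $O(N^{j/2})$, and so does one component of a vector valued monomial of degree $2j+1$. This is because the graphs for the variance have at most $j$ index loops and only logarithmic singularities. Lemma 2.1(b) transfers such bounds to $\nu$. When the kernels decay exponentially, we first split them into cells, and the decay absorbs the factor $\rho^d$.

### 4.1 The Finite Size Criterion at Large N

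**Proposition 4.1.** *The bound (2.3) holds with $C_0=C$ and $\eta=CR^2e^{-mR}+C_RN^{-1/2}$.*

*Proof.* Let $\chi$ be a smooth cutoff about the centre of $\square_{x_i}$, equal to $1$ up to radius $R/2-6$ and to $0$ beyond $R/2-5$. For $y\in A_{x_i}$, let $u_y$ be $\chi$ times the Green's function of the plane with pole $y$, and let $v_y=\delta_y-(m^2-\Delta)u_y$. Then $v_y$ is supported where $\nabla\chi\ne0$, and $\|v_y\|_{C^1}\le Ce^{-mR/2}$.

Apply (4.1) with $f=\delta_y-v_y$, first to $\Phi_1(y)$ and then to $\Phi_2(y)$. The other factors in (2.3) do not depend on the field in the disc. So we may replace $Q_{x_i}$ by $Q_i'+Q_i''$, where
$$Q_i'=\int_{A_{x_i}}(\Phi_1.v_y)(\Phi_2.v_y)\,dy,\qquad Q_i''=-\frac\lambda N\int_{A_{x_i}}\big[(\mathsf J_1.u_y)\Phi_2(y)+(\Phi_1.v_y)(\mathsf J_2.u_y)\big]dy .$$
Both are local in the disc, so this can be done for every $i$.

The counting rule gives $\|Q_i''\|_{L^2(\mu)}\le C_RN^{-1/2}$. Moreover,
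$$|Q_i'|\le CRe^{-mR}\sum_x\|\chi_x(\Phi_1,\Phi_2)\|_{H^{-1}}^2,$$
where the sum is over $O(R)$ cells, and these sets of cells are disjoint for different $i$. Expand $\prod_i(|Q_i'|+|Q_i''|)$ and separate the two types of factor by Hölder's inequality. Lemma 2.1(a) applies to the first type with $\rho$ of order one, and to the second with $\rho=R$. ∎

### 4.2 Moments

**Lemma 4.2.** *For $f,h\in C_c^\infty$, let $\Gamma(f,h)=\frac1N\sum_i(\Phi_i.f)(\Phi_i.h)$. Then*
$$\|\Gamma(f,h)-\langle f,Gh\rangle\|_{L^q(\nu)}\le C_qN^{-1/2},\qquad|\mathbb E^\nu\Gamma(f,h)-\langle f,Gh\rangle|\le CN^{-1}.\tag{4.3}$$
*With $\phi=(Gf)^2$, the fourth cumulant $\kappa_4$ of $\Phi_1.f$ satisfies*
$$N\kappa_4=-6\lambda\langle\phi,(1+\lambda\Pi)^{-1}\phi\rangle+O(N^{-1/2}).\tag{4.4}$$

*Proof.* The first bound is the counting rule. Let $\varsigma=\mathbb E^\nu\!:\!|\Phi(x)|^2\!:$, which is independent of $x$. By (4.1) and (4.2),
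$$\Big(1+\lambda\big(1+\tfrac2N\big)\|G\|_{L^2}^2\Big)\varsigma=-\frac\lambda{N\ell^2}\,\mathbb E^\nu\int_{\square_0}\int G(x-y):\!\Phi(x)\cdot\mathsf J(y)\!:dy\,dx=O(1).$$
In the same way,
$$\mathbb E^\nu\Gamma(f,h)=\langle f,Gh\rangle-\frac{\lambda(N+2)}{N^2}\,\varsigma\,\langle Gf,Gh\rangle+O(N^{-1}).$$
This proves (4.3).

For a symmetric operator $K$, set $\tau_K=N^{-1/2}:\!\langle\Phi,K\Phi\rangle\!:$ and $\phi_K(y)=(GKG)(y,y)$. Formulas (4.1) and (4.2) give
$$\mathbb E^\nu[\tau_K\tau_{K'}]=2\operatorname{Tr}(KGK'G)-\lambda\big(1+\tfrac2N\big)\mathbb E^\nu[(\sigma.\phi_K)\tau_{K'}]+\mathbb E^\nu\mathcal R,\tag{4.5}$$
where
$$\mathcal R=\frac2N:\!\langle\Phi,KGK'\Phi\rangle\!:-\;\frac\lambda{N^{3/2}}\,\tau_{K'}\int:\!(GK\Phi)\cdot\mathsf J\!:dy .$$

Let $v=(1+\lambda\Pi)^{-1}\phi$. Since $1+\lambda\Pi\ge1$ and $\Pi$ decays exponentially, conjugation by a weak exponential weight shows that $v$ decays exponentially, uniformly in $L$. Take $K'=f\otimes f$ and $K=f\otimes f-\lambda v$, with $v$ acting by multiplication. Then $\phi_K=v$, so the terms containing $\sigma.v$ in (4.5) cancel up to $O(N^{-1})$. The counting rule gives $\mathbb E^\nu\mathcal R=O(N^{-1/2})$. Therefore
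$$N^{-1}\operatorname{Var}^\nu|\Phi.f|^2=2\langle f,Gf\rangle^2-2\lambda\langle v,\phi\rangle+O(N^{-1/2}).$$
By $O(N)$ invariance, $\operatorname{Var}^\nu|\Phi.f|^2=\frac13N(N+2)\kappa_4+2N(\mathbb E^\nu\Gamma(f,f))^2$. Together with (4.3), this gives (4.4). ∎

### 4.3 Box Doubling

We first need the leading term of the expansion in [Ku2], with control of its dependence on the volume.

**Lemma 4.3.** *There is $a=a(m,\lambda)$ such that $\ln\mathbb E^\mu e^{-V}=aL^2+O(L^CN^{-1/2}+e^{-cL})$.*

*Proof.* All estimates so far are uniform for couplings in $(0,\lambda]$. We compute $\partial_\lambda\ln\mathbb E^\mu e^{-V}=-\frac1{4N}\mathbb E^\nu\int:\!|\Phi|^4\!:$. By (4.1), this equals
$$\frac\lambda{4N^2}\,\mathbb E^\nu\iint G(x-y)\,\mathsf J(x)\cdot\mathsf J(y)\,dx\,dy .$$
Write $\Phi_x=\Phi(x)$ and $G=G(x-y)$. Wick's theorem gives
$$\begin{aligned}\mathsf J(x)\cdot\mathsf J(y)={}&:\!|\Phi_x|^2|\Phi_y|^2\,\Phi_x\cdot\Phi_y\!:+\,G:\!\big((N+4)|\Phi_x|^2|\Phi_y|^2+4(\Phi_x\cdot\Phi_y)^2\big)\!:\\&+6(N+2)G^2:\!\Phi_x\cdot\Phi_y\!:+\,2N(N+2)G^3 .\end{aligned}$$
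By the counting rule, this is $N^2G\,\sigma(x)\sigma(y)$ plus terms of size $N^{3/2}$. With $(e_p)$ the real orthonormal Fourier basis, the derivative is therefore
$$\frac\lambda4\sum_p\hat\Pi(p)\,\mathbb E^\nu(\sigma.e_p)^2+O(L^CN^{-1/2}).$$

Apply (4.5) with $K=K'$ equal to multiplication by $e_p$. Then $\phi_K=\hat\Pi(p)e_p$ and $\operatorname{Tr}(KGKG)=\hat\Pi(p)$. Also $\|\tau_K\|_{L^2(\mu)}^2=2\hat\Pi(p)$ and $\operatorname{Tr}(KG)^4\le\hat\Pi(p)^2$, so $|\mathbb E^\nu\mathcal R|\le CL^CN^{-1/2}\hat\Pi(p)^{1/2}$. Since $\hat\Pi(p)\le C\ln(2+|p|)/(1+|p|^2)$, these errors are summable against $\hat\Pi(p)$. Solving for $\mathbb E^\nu(\sigma.e_p)^2$ and integrating in $\lambda$, we find
$$\ln\mathbb E^\mu e^{-V}=\frac12\sum_p\Big(\lambda\hat\Pi(p)-\ln\big(1+\lambda\hat\Pi(p)\big)\Big)+O(L^CN^{-1/2}).$$
Finally, $\Pi$ differs in $L^2$ by $O(e^{-cL})$ from the periodization of its counterpart on $\mathbb R^2$. For the latter, the summand is analytic and integrable in a complex strip. Poisson summation completes the proof. ∎

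**Proposition 4.4.** *There are $\kappa>0$ and $N_0$ with the following property. Let $N\ge N_0$, and let $F,H$ be bounded continuous cylindrical functionals supported in vertical strips at distance $d$. Then for large $L$*
$$|\operatorname{Cov}^\nu(F,H)|\le\|F\|_\infty\|H\|_\infty\big(e^{-\kappa d}+Ce^{-\kappa L/2}\big).$$

*Proof.* Write $L=2^kL'$ with $k\ge1$ and $L'\in[A\ln N,2A\ln N]$, where $A$ is a large constant. Take the lattice action that approximates $\nu$ on $\Lambda_L$, keeping its Wick constant fixed. Let $Z(t,w)$ be the partition function of this action on the $t\times w$ torus, and set
$$\mathcal D(t,w)=4\ln Z(t,w)-\ln Z(2t,2w).$$
Terms of $\ln Z$ proportional to the area cancel in $\mathcal D$.

**Step 1: $\mathcal D(L',L')\le N^{-1/4}$ for small $\epsilon$.** Consider the square torus of side $L'$ or $2L'$. By the method of images, the Gaussian part of $\ln Z$ is proportional to the area up to $O(Ne^{-cL'})$. Likewise, the Wick constant of this torus exceeds the fixed one by some $\delta=O(e^{-cL'})$. So the interaction is
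$$V+\frac\lambda2\Big(1+\frac2N\Big)\delta\sqrt N\,X+O(N\delta^2L'^2),\qquad X=\int\sigma,$$
where $V$ and $\sigma$ are Wick ordered on this torus.

A Gaussian computation, Cauchy–Schwarz and (F1) give $\ln\mathbb E^\nu e^{\pm t_0X}\le CL'^2$ for a small fixed $t_0$. By convexity, $|\ln\mathbb E^\nu e^{tX}|\le C|t|L'^2$ for $|t|\le t_0$. For large $A$, all these corrections are $O(N^{-1/2})$. The claim follows from (F4) and Lemma 4.3.

**Step 2: doubling.** This step is the argument of [O2, Section 2]. We have $Z(t,w)=\operatorname{Tr}\mathbf T_w^{t/\epsilon}$, where the transfer operator $\mathbf T_w$ is positive semidefinite and trace class, with eigenvalues $\zeta_1\ge\zeta_2\ge\cdots$. Set
$$p(t,w)=2\ln Z(t,w)-\ln Z(2t,w)\ge0,\qquad s(t,w)=\sum_{j\ge2}(\zeta_j/\zeta_1)^{t/\epsilon}.$$
Then $s(t,w)\le e^{p(t,w)}-1$ and $p(2t,w)\le2s(t,w)^2$. So $p(2t,w)\le4p(t,w)^2$ whenever $p(t,w)\le\frac14$. Since $Z$ is symmetric in its arguments,
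$$\mathcal D(t,w)=2p(t,w)+p(w,2t)=2p(w,t)+p(t,2w).$$

Suppose that $\mathcal D=\mathcal D(t,t)$ is small. Then $p(t,2t)\le\mathcal D$, so $p(2t,2t)\le4\mathcal D^2$. Next, $p(t,4t)\le\mathcal D(t,2t)\le3\mathcal D$, so $p(2t,4t)\le36\mathcal D^2$. Therefore $\mathcal D(2t,2t)\le44\mathcal D^2$. Iterating from Step 1 gives, for large $N$,
$$s(L/2,L)\le2\mathcal D(L/2,L/2)\le e^{-\kappa L/2},\qquad\kappa=\frac1{10A}.$$
In particular, $(\zeta_2/\zeta_1)^{1/\epsilon}\le e^{-\kappa}$ for $\mathbf T_L$.

**Step 3: correlations.** Divide $\mathbf T_L$ by $\zeta_1$. The operator obtained by inserting $F$ in a strip has norm at most $\|F\|_\infty$, because its kernel is dominated by $\|F\|_\infty$ times that of a power of $\mathbf T_L$. For large $L$, the long way around the torus between the strips has length at least $L/2$. Replacing the corresponding power of $\mathbf T_L$ by the ground state projection costs $O(s(L/2,L))$ in trace norm. The remaining truncated correlation is at most $\|F\|_\infty\|H\|_\infty e^{-\kappa d}$. Now let $\epsilon\to0$. ∎

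## 5. The Linear Sigma Model on the Plane

By Lemma 2.1, smeared fields have exponential moments uniformly in $L$. Hence expectations of continuous cylindrical functionals of polynomial growth converge along a subsequence defining $\nu^N$. The state $\nu^N$ is reflection positive, and invariant under $O(N)$, translations and the symmetries of the square.

### 5.1 Reflection Positivity

Let $\theta$ be the reflection in $\{x_1=0\}$. Let $\mathcal E_+$ be the $L^2$ closure of the cylindrical functionals supported in $\{x_1>0\}$. By the Osterwalder–Schrader construction [GJ, Chapter 6], for $F\in\mathcal E_+$ the function
$$t\mapsto\operatorname{Cov}(\theta F,F_{te_1})$$
is the Laplace transform of a positive spectral measure on $[0,\infty)$. It is $O(e^{-\kappa t})$ exactly when that measure is supported in $[\kappa,\infty)$. The set $\mathcal E_\kappa$ of such $F$ is therefore a closed subspace, and
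$$|\operatorname{Cov}(\theta H,F_{te_1})|\le e^{-\kappa t}\|F\|_2\|H\|_2,\qquad F\in\mathcal E_\kappa,\ H\in\mathcal E_+.\tag{5.1}$$
By the symmetries of the square, (5.1) gives (1.2) with rate $\kappa/\sqrt2$ for any symmetric class of observables whose members in $\mathcal E_+$ lie in $\mathcal E_\kappa$.

### 5.2 Proof of Theorem 1.1

**The two-point function.** For fixed $N\ge3$, take $s=\frac12$ in Proposition 2.2. By Proposition 3.1, we can choose $R$ with $C_sR\eta^{1/2}\le\frac12$. The two-point function of cells then decays exponentially, uniformly in $L$. The lattice two-point function is pointwise nonnegative by (2.4), so this bound extends to bounded test functions of compact support.

For large $N$, use Proposition 4.1 and (2.1) instead. Given $s$, take $R$ large and then $N$ large. Then $C_sR\eta^{1-s}\le e^{-(1-2s)m_*R}$ for large $L$. Hence
$$\liminf_{N\to\infty}M(\nu^N)\ge m_*,\tag{5.2}$$
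uniformly in the choice of states. In particular, a single rate $\kappa>0$ works for all $N\ge3$.

**Case 1.** Suppose first that $F$ is odd under a reflection of $\mathbb R^N$, which we may take to be $\Phi_1\mapsto-\Phi_1$. On the lattice, condition on $\Phi_2,\dots,\Phi_N$. Then $\Phi_1$ is a ferromagnet with even single site measures. It satisfies the FKG inequality, and $F$ has conditional mean zero.

Let $f$ and $h$ be the sums of the absolute values of the test functions in $F$ and $H$. The functions $\operatorname{Lip}(F)\,\Phi_1.f\pm F$ are increasing in $\Phi_1$, and similarly for $H$. As in [Ne], it follows that
$$|\mathbb E[FH_z]|\le\operatorname{Lip}(F)\operatorname{Lip}(H)\,\mathbb E[(\Phi_1.f)(\Phi_1.h)_z]\le Ce^{-\kappa|z|}.$$
Every $O\in O(N)$ is a product of at most $N$ reflections. So $F-F\circ O$ telescopes into at most $N$ Lipschitz functionals, each odd under a reflection. Averaging over $O$ proves (1.2) when $\bar F=0$.

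**Case 2.** Let $F=\prod_a\Phi_1.f_a$, with $f_a\ge0$ supported in $\{x_1>0\}$, and let $F'$ be the same monomial in $\Phi_3$. For $N\in\{3,4\}$,
$$\operatorname{Cov}(\theta F,F'_{te_1})\le0.\tag{5.3}$$
Inequalities of this type go back to [Du, KPV], and the same decomposition is used for invariant observables in [O2]. We recall the argument.

On the lattice, let $\varrho$ and $\varrho'$ be the lengths of $(\Phi_1,\Phi_2)$ and $(\Phi_3,\dots,\Phi_N)$. Given these lengths, the directions form two independent XY or Ising ferromagnets. By Ginibre's inequalities [Gi], their log partition functions have nonnegative mixed second derivatives in $\varrho$ and in $\varrho'$ respectively. The remaining coupling is $\exp(-c\sum_y\varrho_y^2\varrho_y'^2)$. Hence $(\varrho,-\varrho')$ satisfies the FKG lattice condition. Again by [Gi], the conditional means of $\theta F$ and $F'_{te_1}$ are increasing in $\varrho$ and $\varrho'$ respectively. This proves (5.3).

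By truncation, $F-F'$ is an $L^2$ limit of Lipschitz functionals with zero $O(N)$ average. So $F-F'\in\mathcal E_\kappa$ by Case 1. Then (5.3) and (5.1) give
$$0\le\operatorname{Cov}(\theta F,F_{te_1})\le\operatorname{Cov}(\theta F,(F-F')_{te_1})\le Ce^{-\kappa t}.$$
Thus $\mathcal E_\kappa$ contains all cylindrical polynomials in $\Phi_1$ supported in the half plane. These are dense among square integrable functions of $\Phi_1$ in the half plane, because exponential moments are finite. Section 5.1 concludes the argument.

**Case 3.** By Proposition 4.4, $\mathcal E_\kappa$ contains every bounded continuous cylindrical functional in $\mathcal E_+$. Hence $\mathcal E_\kappa=\mathcal E_+$. ∎

### 5.3 Proof of Theorem 1.2

**Part 1.** We may assume that the $f_a$ are linearly independent. We may also assume that $N$ is large, since bounded $N$ is covered by the moment bounds. Let $\Gamma=(\Gamma(f_a,f_b))_{a,b}$, and let $\Sigma>0$ be the covariance matrix of $(\Psi.f_a)_a$ under $\mu_{m_*}$. By (4.3) and (2.1), under both $\nu^N$ and $\mu_{m_*}^{\otimes N}$,
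$$|\mathbb E\Gamma-\Sigma|\le CN^{-1},\qquad\|\Gamma-\Sigma\|_{L^p}\le C_pN^{-1/2}.\tag{5.4}$$

Both measures are $O(N)$-invariant. As in [DF], the vector $(\Phi_i.f_a)_a$ therefore has the law of $\Gamma^{1/2}U$. Here $U$ is independent of $\Gamma$ and consists of $k$ coordinates of a uniform point on the sphere of radius $\sqrt N$. So both integrals in (1.4) have the form $\mathbb E\,\Xi_N(\Gamma)$, with the same function $\Xi_N(\Gamma)=\mathbb E_U\psi(\Gamma^{1/2}U)$.

We have $|\Xi_N(\Gamma)|\le C(1+|\Gamma|)^q$. For $\Gamma$ near $\Sigma$, the vector $\Gamma^{1/2}U$ has density
$$c_N(\det\Gamma)^{-1/2}\big(1-x\cdot\Gamma^{-1}x/N\big)_+^{(N-k-2)/2},\qquad c_N\le C .$$
This density and its first two derivatives in $\Gamma$ are bounded by $Ce^{-c|x|^2}$, uniformly in large $N$. Hence $|D\Xi_N(\Sigma)|\le C$ and, for all $\Gamma$,
$$|\Xi_N(\Gamma)-\Xi_N(\Sigma)-D\Xi_N(\Sigma)(\Gamma-\Sigma)|\le C|\Gamma-\Sigma|^2(1+|\Gamma|)^q .$$
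By (5.4), both integrals equal $\Xi_N(\Sigma)+O(N^{-1})$.

**Part 2.** This follows from (4.4), since $\langle\phi,(1+\lambda\Pi)^{-1}\phi\rangle\ge\|\phi\|_2^2/(1+\lambda\|\Pi\|_{L^1})\ge c$.

**Part 3.** Take a nonzero $f\ge0$ supported in $\{x_1>0\}$, and let $S_N(t)=\mathbb E[\theta(\Phi_1.f)\,(\Phi_1.f)_{te_1}]$. By Section 5.1, $S_N$ is log-convex. So $M(\nu^N)\le t^{-1}\ln(S_N(0)/S_N(t))$ for every $t>0$. Let $N\to\infty$ using (4.3), and then let $t\to\infty$. This gives $\limsup M(\nu^N)\le m_*$, and (5.2) is the matching lower bound. ∎

## Appendix A. Proof of the Twist Estimate

The fourth variation in two noncommuting directions, its parity cancellation and the nonnegative square in Step 3 are taken from [O1]. We use localized test functions in place of the Fourier families there, together with the two-sided bound (A.4). This makes the estimate depend only on the average $Y$.

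Fix the spins outside $D$. Let $\mathcal Z(\theta)$ be the integral of $e^{-\sum H_x}$ over the spins in $D$, with the inner spins multiplied by $e^{\theta T_3}$. We will show that
$$\mathcal Z''\ge-\delta\mathcal Z,\qquad\delta=CY/\ln R.\tag{A.1}$$

This suffices. Integrate (A.1) over a period against $1+\cos(q\theta+\alpha)\ge0$, for all $\alpha$. For $q\ne0$ this gives $|\int e^{iq\theta}\mathcal Z|\le2\delta\int\mathcal Z$. Now $F'$ is a ratio of integrals over the inner spins. Averaging both integrals over a common rotation of those spins gives $|F'|\le2\delta\|F\|_\infty$. The charge and support of $F'$ follow from invariance and finite range.

Since the fixed spins are arbitrary, it is enough to prove (A.1) at $\theta=0$. Below, $\langle\cdot\rangle$ is the conditional expectation in $D$.

**Step 1: gauge fields.** An *edge based at $x$* is a pair $e=(x,y)$ with $|x-y|\le r$. For real functions $f,h$ on sites and $b$ on edges, write
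$$\nabla f(e)=f(y)-f(x),\qquad(h\nabla f)(e)=h(x)\nabla f(e),\qquad\|b\|_K^2=\sum_{e=(x,y)}K_x\,b(e)^2 .$$
For $A_e\in SO(3)$, let $H^A=\sum_xH_x((A_{xy}g_y)_y)$, and let $\mathcal Z[A]$ be the corresponding integral. If $u_x\in SO(3)$ is the identity outside $D$, then invariance and a change of variables give
$$\mathcal Z[A]=\mathcal Z[(u_xA_{xy}u_y^{-1})].$$

Define
$$X_i(b)=\partial_sH^{\exp(sbT_i)}\big|_{s=0},\qquad B(b,b')=\mathcal Z^{-1}\partial_s\partial_t\mathcal Z[e^{(sb+tb')T_3}]\big|_{s=t=0}.$$
Then
$$|B(b,b')-\langle X_3(b)X_3(b')\rangle|\le C\|b\|_K\|b'\|_K.\tag{A.2}$$

Let $f$ be supported in $D$. Gauge invariance gives $B(b,\nabla f)=0$, and shows that $\mathcal Z[e^{s\nabla fT_i}]$ is constant in $s$. Taylor's formula then yields $\langle e^{-sX_i(\nabla f)}\rangle\le e^{Cs^2\|\nabla f\|_K^2}$ for all real $s$. Hence
$$\langle X_i(\nabla f)^4\rangle^{1/4}\le C\|\nabla f\|_K .$$

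Finally, let $v$ be $C/R$-Lipschitz, equal to $1$ for $|x|\le2R$ and to $0$ for $|x|\ge3R$. Then $\mathcal Z(\theta)=\mathcal Z[e^{\theta\nabla vT_3}]$. So we must bound $B(\nabla v,\nabla v)$ from below.

**Step 2: the fourth variation.** Let $U(a,b)=\mathcal Z[e^{aT_1}e^{bT_2}]/\mathcal Z$, and let $f,h$ be supported in $D$. The gauge transformation $u=e^{sfT_1}e^{thT_2}$ turns $e^{s\nabla fT_1}e^{t\nabla hT_2}$ into
$$e^{sf(x)T_1}\Big(e^{th(x)T_2}e^{s\nabla fT_1}e^{-th(x)T_2}e^{-s\nabla fT_1}\Big)e^{-sf(x)T_1}.$$
Its logarithm vanishes when $s=0$ or $t=0$, and its $st$ coefficient is $-(h\nabla f)T_3$.

Conjugation by $e^{\pi T_1}$ changes the sign of $t$, and conjugation by $e^{\pi T_2}$ changes the sign of $s$. So the $s^2t^2$ coefficient of the logarithm lies in $\mathbb RT_1\cap\mathbb RT_2=\{0\}$. It follows that $\partial_s^2\partial_t^2U(s\nabla f,t\nabla h)|_0=2B(h\nabla f,h\nabla f)$.

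Write $U_4$ for the mixed derivative of $U$ at zero that has order two in each argument. Polarizing gives
$$U_4(\nabla f,\nabla f';\nabla h,\nabla h')=B(h\nabla f,h'\nabla f')+B(h'\nabla f,h\nabla f').\tag{A.3}$$

On the other hand, $U_4$ is a sum over the partitions of its four arguments. Each term is the expectation of a product of derivatives of $-H^A$, one for each part. Singletons are controlled in $L^4$ by Step 1. A larger part is bounded pointwise by $C$ times the product of the $K$-norms of its arguments, because $K_x\ge1$. So $|B(h\nabla f,h\nabla f)|\le C\|\nabla f\|_K^2\|\nabla h\|_K^2$, and by (A.2)
$$\langle X_3(h\nabla f)^2\rangle\le C\|\nabla f\|_K^2\|\nabla h\|_K^2+C\|h\nabla f\|_K^2.\tag{A.4}$$

**Step 3: a multiscale family.** Let $\ell_j=2^jr$ for $1\le j\le n$, with $n$ maximal such that $\ell_n\le R/100$. Thus $n$ is comparable to $\ln R$.

For $k=(j,z)$ with $z\in\ell_j\mathbb Z^2$, write $\ell_k=\ell_j$. Let $h_k$ be the product of tent functions of half width $\ell_j$ centred at $z$. At each scale these form a partition of unity. Let $\chi_k$ be a $C/\ell_j$-Lipschitz cutoff, equal to $1$ for $|x-z|\le2\ell_j$ and to $0$ for $|x-z|\ge3\ell_j$. Set
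$$f_k=n^{-1}(v-v(z))\chi_k,$$
and keep only those $k$ with $f_k\ne0$. All these functions are supported well inside $D$, and
$$\sum_kh_k\nabla f_k=\nabla v,\qquad\operatorname{Lip}f_k\le\frac C{nR},\qquad\operatorname{Lip}h_k\le\frac C{\ell_k}.$$
Summing (A.3) gives
$$B(\nabla v,\nabla v)=\sum_{k,l}U_4(\nabla f_k,\nabla f_l;\nabla h_k,\nabla h_l)-\sum_{k,l}B(h_l\nabla f_k,h_k\nabla f_l).\tag{A.5}$$

Let $w(e,e')=\sum_k\nabla f_k(e)\nabla h_k(e')$. In either variable, $w$ is the gradient of a function supported in $D$. For edges based at $x$ and $x'$, summing over scales gives
$$|w(e,e')|\le\bar w(x,x'):=\frac{C\,1_D(x)1_D(x')}{nR(1+|x-x'|)}.$$
Hence
$$\mathcal S:=\sum_{x,x'}K_xK_{x'}\bar w(x,x')^2\le\frac{CY\ln R}{n^2}\le\frac{CY}n .$$

The first sum in (A.5) is the contraction of $w(e_1,e_2)w(e_3,e_4)$ with the derivative $\partial_{a(e_1)}\partial_{b(e_2)}\partial_{a(e_3)}\partial_{b(e_4)}U$. Expand it over partitions of $\{1,2,3,4\}$. The four partitions that refine $\{1,2\},\{3,4\}$ add up to
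$$\Big\langle\Big(\sum_{e,e'}w(e,e')\big[\partial_{a(e)}H^A\,\partial_{b(e')}H^A-\partial_{a(e)}\partial_{b(e')}H^A\big]\Big)^2\Big\rangle\ge0 .$$

Consider the other eleven partitions. A part of size at least two forces its edges to have a common base $x$, and costs $CK_x$. A singleton gives $X_2(w(e,\cdot))$ or $X_1(w(\cdot,e))$. For $e$ based at $x$, Step 1 bounds the $L^2$ norm of these by $C\omega_x$, where $\omega_x^2=\sum_{x'}K_{x'}\bar w(x,x')^2$. Up to a constant, the contributions are as follows.

| Part sizes | Bound |
|---|---|
| $2,1,1$ | $\sum_xK_x\omega_x^2$ |
| $2,2$ | $\sum_{x,x'}K_xK_{x'}\bar w(x,x')^2$ |
| $3,1$ | $\sum_xK_x\bar w(x,x)\,\omega_x$ |
| $4$ | $\sum_xK_x\bar w(x,x)^2$ |

Each of these is at most $\mathcal S$. So the first sum in (A.5) is at least $-CY/n$.

**Step 4: the cross terms.** Take a pair of indices with scales $\ell\le\ell'$. Let $z$ be the centre of the index with scale $\ell$, and let $W$ be the box of radius $6\ell$ about $z$. For a given small index and a given $\ell'$, only boundedly many large indices contribute.

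In each of $h_l\nabla f_k$ and $h_k\nabla f_l$, replace the factor $\varphi$ of scale $\ell'$ by $(\varphi-\varphi(z))\tilde\chi$. Here $\tilde\chi$ is a cutoff from radius $4\ell$ to radius $5\ell$ about $z$. This changes the edge field at most by the gradient of a function supported in $D$, so $B$ is unchanged. Lipschitz constants grow by a bounded factor.

All four functions are now supported in $W$. Since $\sum_WK_x\ge\ell^2$, the bounds (A.2) and (A.4) and Cauchy–Schwarz give
$$|B(h_l\nabla f_k,h_k\nabla f_l)|\le\frac{C\big(\sum_WK_x\big)^2}{n^2R^2\ell\ell'}\le\frac C{n^2R^2}\,\frac\ell{\ell'}\sum_WK_x^2 .$$
At each scale the boxes $W$ lie in $D$ and have bounded overlap. Summing over centres gives $CYn^{-2}\ell/\ell'$, and summing over scales gives $CY/n$. With Step 3, we obtain $B(\nabla v,\nabla v)\ge-CY/n$, which is (A.1). ∎
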